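\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\x{\mathbf{x}}
\def\p{\mathbf{p}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\dist{\mathrm{dist}}

\title{The Bugeaud--Durand formula for Cantor dusts in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^d$ be a product of missing digit Cantor sets in a common base $b$, and let $\Delta=\dim_H K$. When $d$ is large enough in terms of $b$, we determine how many points of $K$ can be approximated by rational vectors at each possible rate. More precisely, we prove the following:
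\begin{enumerate}
\item For every $\tau\geq 1+1/d$, the set of $\x\in K$ with $|\x-\p/q|\leq q^{-\tau}$ for infinitely many $(\p,q)$ has Hausdorff dimension
$$\max\left\{\Delta+\frac{d+1}{\tau}-d,\ \frac{\Delta}{\tau}\right\}.$$
This is the $d$-dimensional form of a formula conjectured by Bugeaud and Durand, including its phase transition.
\item For every $\delta\leq 1/T$, the number of rational vectors with denominator at most $T$ lying within $\delta$ of $K$ is $O(T^{d+1}\delta^{d-\Delta}+T^{\Delta}(\log T)^{C})$.
\end{enumerate}
The conjecture remains open for $d=1$. There we obtain the upper bound $(1+o(1))/\tau$ as $\tau\to\infty$.
\end{abstract}

\section{Introduction}
Mahler \cite{Mah} asked how closely the points of a Cantor set can be approximated by rationals. For a typical point this question now has a complete answer, but much less is known about the exceptional points. Bugeaud and Durand \cite{BD} conjectured a formula for the dimension of the set of points approximable to a given order. Their formula has a phase transition: beyond a critical order, the rationals coming from the digit structure of the set should outnumber all the others. In this paper we prove this formula, for every order of approximation, for products of sufficiently many Cantor sets. Our main results are the next two theorems.

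\begin{thm}\label{thm:dimension}
For every integer $b\geq 3$ there exists $d_0$ with the following property. Let $d\geq d_0$, let $K=K_1\times\cdots\times K_d$ be a product of missing digit sets in base $b$, and let $\Delta=\dim_H K$. For $\tau\in[1+1/d,\infty)$ put
$$s(\tau)=\max\left\{\Delta+\frac{d+1}{\tau}-d,\ \frac{\Delta}{\tau}\right\}.$$
\begin{enumerate}
\item If $\Psi:\N\to(0,\infty)$ is decreasing and has lower order $\tau$, then $\dim_H(K\cap W(\Psi))=s(\tau)$.
\item The set of $\x\in K$ whose approximation exponent equals $\tau$ also has Hausdorff dimension $s(\tau)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:count}
For every integer $b\geq 3$ there exist $d_0$ and $C$ with the following property. Let $d\geq d_0$, let $K$ and $\Delta$ be as above, and let
$$\cN_K(T,\delta)=\#\{(\p,q)\in\Z^d\times\N:\ q\leq T,\ \dist(\p/q,K)\leq\delta\}.$$
Then for all $T\geq2$ and $0\leq\delta\leq 1/T$ we have
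$$\cN_K(T,\delta)\ll T^{d+1}\delta^{d-\Delta}+T^{\Delta}(\log T)^{C}.$$
\end{thm}

The terms used here are defined in Sections \ref{sec:background} and \ref{sec:prelim}. The basic example is $K=\mathcal{C}^d$, where $\mathcal{C}$ is the middle third Cantor set. The two expressions in the definition of $s(\tau)$ agree at
$$\tau_c=1+\frac{1}{d-\Delta}.$$
The first is the larger when $\tau<\tau_c$, and the second is the larger when $\tau>\tau_c$. The constant $d_0$ is effective, and we have made no attempt to keep it small. Some restriction on $d$ is necessary: in Section \ref{sec:example} we show that $d_0$ must tend to infinity with $b$.

High dimension helps for two reasons. First, $\tau_c$ is close to $1$. As $\cN_K(T,\delta)$ is monotone in $\delta$, it is therefore enough to count rationals when $\delta$ is only slightly smaller than $1/T$. Second, the contribution of a denominator $q$ is a product of $d$ one-dimensional counts, so any saving in those counts is raised to the power $d$. What remains is to show that very few denominators give only a small saving. This is Proposition \ref{prop:multipliers}, which says that the number of $q\leq T$ failing to equidistribute a Cantor measure at scale $1/H$ is polynomial in $H$ and $\log T$.

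\subsection{Diophantine approximation on fractals}\label{sec:background}
We now place these theorems in context and state two further results.

\subsubsection{Well approximable vectors}
Let $|\cdot|$ be the supremum norm. For a decreasing function $\Psi:\N\to(0,\infty)$ let
$$W(\Psi)=\{\x\in\R^d:\ |\x-\p/q|\leq\Psi(q)\textrm{ for infinitely many }(\p,q)\in\Z^d\times\N\}.$$
The \emph{lower order} of $\Psi$ is $\liminf_{q\to\infty}\log(1/\Psi(q))/\log q$. We write $W(\tau)$ when $\Psi(q)=q^{-\tau}$. The \emph{approximation exponent} of $\x$ is the supremum of those $\tau$ for which $\x\in W(\tau)$. By Dirichlet's theorem it is at least $1+1/d$, and by Jarn\'ik's theorem $\dim_H W(\tau)=(d+1)/\tau$ for $\tau\geq1+1/d$.

The measure of $W(\Psi)$ with respect to fractal measures was studied by Weiss \cite{Wei}, by Kleinbock, Lindenstrauss and Weiss \cite{KLW}, and by Pollington and Velani \cite{PV}. Baker \cite{Bak} used a disintegration to extend the convergence theorem of \cite{PV} to self-similar measures with arbitrary overlaps. After work of Khalil and Luethi \cite{KL}, the full Khintchine dichotomy for self-similar measures was proved by B\'enard, He and Zhang \cite{BHZ1,BHZ2}.

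These results show that $W(\tau)$ is a null set when $\tau>1+1/d$, and the next question is its dimension. Let $\kappa=\log2/\log3$. For $\tau\geq2$ we have
\begin{equation}\label{eq:known}
\frac{\kappa}{\tau}\leq\dim_H(\mathcal{C}\cap W(\tau))\leq\frac{2\kappa}{\tau}.
\end{equation}
The lower bound is due to Levesley, Salp and Velani \cite{LSV}, who used rationals whose denominators are powers of $3$. The upper bound follows from \cite{PV}. On the basis of a random model, Bugeaud and Durand \cite{BD} conjectured that
$$\dim_H(\mathcal{C}\cap W(\tau))=\max\left\{\kappa+\frac2\tau-1,\ \frac{\kappa}{\tau}\right\}.$$
This is the formula of Theorem \ref{thm:dimension} with $d=1$.

Progress on the conjecture has mainly concerned the first expression, with $\tau$ close to the Dirichlet exponent. Yu \cite{Yu} and Chow, Varj\'u and Yu \cite{CVY} treated missing digit sets by Fourier analysis. Results for more general self-similar sets were obtained by Chen \cite{Chen} and by He and Liao \cite{HL1,HL2}. To our knowledge, the second expression has not previously been shown to be an upper bound for any missing digit set, or product of such sets, in any range of $\tau$.

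We do not settle the conjecture when $d$ is small. However, a different argument gives the following bound in every dimension.

\begin{thm}\label{thm:alld}
For every $b\geq3$ there exist $C$ and $\tau_0$ with the following property. Let $d\geq1$, let $K=K_1\times\cdots\times K_d$ be a product of missing digit sets in base $b$, and let $\Delta=\dim_HK$. Then for all $\tau\geq\tau_0$,
$$\frac{\Delta}{\tau}\leq\dim_H(K\cap W(\tau))\leq\frac1\tau\left(\Delta+1-\max_l\dim_HK_l+\frac{C}{\log\tau}\right).$$
\end{thm}

For the middle third Cantor set this replaces the constant $2\kappa=1.26\ldots$ in \eqref{eq:known} by $1+o(1)$ as $\tau\to\infty$.

\subsubsection{Rational points in Cantor sets}
Mahler also asked about approximation by rationals lying in the Cantor set itself. In this connection Broderick, Fishman and Reich \cite{BFR} conjectured that $\mathcal{C}$ contains $O(T^{\kappa+\epsilon})$ rationals with denominator at most $T$. See \cite{CVY,Dav,RSTW} for work on this problem. Theorem \ref{thm:count} gives the analogous statement in high dimensions in a stronger form.

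\begin{cor}\label{cor:intrinsic}
Let $K$ be as in Theorem \ref{thm:count}.
\begin{enumerate}
\item We have $T^{\Delta}\log T\ll\cN_K(T,0)\ll T^{\Delta}(\log T)^C$.
\item Let $\tau\geq1$. The set of $\x\in K$ such that $|\x-\p/q|\leq q^{-\tau}$ for infinitely many $(\p,q)$ with $\p/q\in K$ has Hausdorff dimension $\Delta/\tau$.
\end{enumerate}
\end{cor}
\begin{proof}
Both upper bounds follow from Theorem \ref{thm:count} with $\delta=0$, the second by the natural covering. For $1\leq j\leq n$, there are $\gg b^{n\Delta}$ points of $K$ whose expansion is periodic with period $j$ after the first $n-j$ digits. These points have denominator $b^{n-j}(b^j-1)$, which gives the first lower bound. The second lower bound is Lemma \ref{lem:second}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}
This section fixes notation, records the facts from Fractal Geometry that we need, and sets up our Fourier estimates.

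\subsection{Notation}
The base $b\geq3$ is fixed throughout. We write $\|u\|$ for the distance from $u$ to the nearest integer, and $e(u)=e^{2\pi iu}$. The implied constants in $\ll$ and $O(\cdot)$ may depend on $b$, $d$, $\Psi$ and on fixed auxiliary exponents. Whenever we say that $d$ is large, the threshold depends only on $b$.

We will use two standard facts about a random point $Z$ of $\R/\Z$ or $(\R/\Z)^2$. The first follows from the Fej\'er kernel. The second is a case of the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}.
\begin{enumerate}
\item[(F1)] Suppose that the sum of $|\E\,e(h\cdot Z)|$ over all integer vectors with $|h_i|\leq H_i$ is at most $M$. Then every box with side lengths $O(1/H_i)$ has probability $\ll M/\prod_iH_i$.
\item[(F2)] Suppose that $|\E\,e(h\cdot Z)|\leq\eta^4$ for all integer vectors with $0<|h|\leq\eta^{-3}$. Then the probability of every box differs from its volume by $O(\eta^3)$.
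\end{enumerate}

\subsection{Fractal Geometry}
A \emph{digit set} is a set $D\subset\{0,\ldots,b-1\}$ with $2\leq\#D\leq b-1$. The corresponding \emph{missing digit set} is
$$K_D=\Big\{\sum_{t\geq1}a_tb^{-t}:\ a_t\in D\Big\}.$$
Its dimension is $\kappa_D=\log\#D/\log b$, which lies between
$$\kappa_-=\frac{\log2}{\log b}>0\qquad\textrm{and}\qquad\kappa_+=\frac{\log(b-1)}{\log b}<1.$$
Let $\mu_D$ be the law of $\sum a_tb^{-t}$ when the $a_t$ are independent and uniform in $D$. A ball of radius $r\leq1$ centred in $K_D$ has measure comparable to $r^{\kappa_D}$. Hence
\begin{equation}\label{eq:frostman}
\mu_D(\{y:\|z+\lambda y\|\leq r\})\ll r^{\kappa_D}\qquad(z\in\R,\ 1/b\leq|\lambda|\leq1).
\end{equation}
If $m$ is a non-zero integer and $b^{j-1}<|m|\leq b^j$, then conditioning on the first $j$ digits and using \eqref{eq:frostman} gives
\begin{equation}\label{eq:frostman2}
\mu_D(\{x:\|mx\|\leq r\})\ll r^{\kappa_D}.
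\end{equation}

From now on $K=K_1\times\cdots\times K_d$, where $K_l$ has digit set $D_l$, dimension $\kappa_l$ and measure $\mu_l$. Thus $\Delta=\sum_l\kappa_l$ and
\begin{equation}\label{eq:large}
\Delta\geq d\kappa_-,\qquad d-\Delta\geq d(1-\kappa_+).
\end{equation}
Let $\Sigma=(D_1\times\cdots\times D_d)^{\N}$, let $\pi:\Sigma\to K$ be the coding map, and let $\mu$ be the uniform Bernoulli measure on $\Sigma$. A cylinder of level $j$ has measure $b^{-j\Delta}$. For a finite measure $\nu$ on $\Sigma$ put
$$\cE_j(\nu)=\sum_{U}\nu(U)^2,$$
where the sum is over the cylinders of level $j$.

Our lower bounds come from the following lemma. It is a variant of a lemma of Persson and Reeve \cite{PR}.

\begin{lemma}\label{lem:limsup}
Let $0<s\leq\Delta$, and let $(F_n)$ be a sequence of non-negative locally constant functions on $\Sigma$. Suppose that
\begin{enumerate}
\item $\int_UF_n\,d\mu\to\mu(U)$ for every cylinder $U$;
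\item $\sup_{n,j}b^{js'}\cE_j(F_n\mu)<\infty$ for every $s'<s$.
\end{enumerate}
Then there is a non-zero measure $\nu$, carried by the points lying in infinitely many of the sets $\{F_n>0\}$, such that $\pi\nu$ gives zero mass to every set of Hausdorff dimension less than $s$.
\end{lemma}
\begin{proof}
Write $I_{s'}(\nu)=\sum_jb^{js'}\cE_j(\nu)$. Let $G\geq0$ be locally constant. By the first assumption, $\cE_j(GF_n\mu)\to\cE_j(G\mu)$ for each $j$. By the second assumption and dominated convergence, $I_{s'}(GF_n\mu)\to I_{s'}(G\mu)<\infty$ for each $s'<s$.

Let $s_r$ increase strictly to $s$, and put $G_0=1$. We can therefore choose $n_1<n_2<\cdots$ so that the functions $G_r=G_{r-1}F_{n_r}$ satisfy
$$\Big|\int(G_r-G_{r-1})\,d\mu\Big|\leq4^{-r},\qquad I_{s_t}(G_r\mu)\leq I_{s_t}(G_{r-1}\mu)+2^{-r}\quad(t\leq r).$$
Let $\nu$ be a weak limit point of the measures $G_r\mu$. It is non-zero, it is supported on $\bigcap_r\{F_{n_r}>0\}$, and $I_{s_t}(\nu)<\infty$ for every $t$.

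It follows that for $\nu$-almost every point, the cylinder of level $j$ containing it has mass $O(b^{-js_t})$, with a constant depending on the point and on $t$. A set of diameter $b^{-j}$ meets the images of $O(1)$ cylinders of level $j$. The mass distribution principle now completes the proof.
\end{proof}

\subsection{A general Fourier framework}
Let $g_0=(b-1)!$. If $a$ is uniform in a digit set containing two digits with difference $g$, then $1-|\E\,e(a\theta)|\gg\|g\theta\|^2\gg\|g_0\theta\|^2$. So there is $c_0=c_0(b)>0$ such that $|\E\,e(a\theta)|\leq\exp(-c_0\|g_0\theta\|^2)$ for every digit set. Define
$$\Phi_w(\theta)=\exp\Big(-c_0\sum_{j=0}^{w-1}\|g_0b^j\theta\|^2\Big).$$
Then for all integers $m$ and $1\leq w\leq i$,
\begin{equation}\label{eq:majorant}
\Big|\E\,e\Big(m\sum_{i-w<t\leq i}a_tb^{-t}\Big)\Big|\leq\Phi_w(m/b^i).
\end{equation}
Disjoint blocks of digits are independent, so the bounds \eqref{eq:majorant} for such blocks may be multiplied.

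The next lemma is a large sieve inequality of a familiar kind; compare \cite{May,Yu}.

\begin{lemma}\label{lem:sieve}
For every $\epsilon>0$ there is an integer $k(\epsilon)\geq2$, depending only on $b$ and $\epsilon$, such that the following hold with $k=k(\epsilon)$.
\begin{enumerate}
\item Suppose that every arc of $\R/\Z$ of length $b^{-w}$ contains at most $M$ terms of a finite sequence $(\theta_\alpha)$. Then $\sum_\alpha\Phi_w(\theta_\alpha)^k\ll Mb^{\epsilon w}$.
\item Let $h\neq0$ and $m$ be integers, let $1\leq w\leq i\leq n$, and let $\rho>0$. Then
$$\#\{1\leq q\leq b^n:\ \Phi_w((hq+m)/b^i)\geq\rho\}\ll|h|\rho^{-k}b^{n-w+\epsilon w}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Every arc of length $b^{-w}$ contains $O(M)$ of the points $g_0\theta_\alpha$. The sum $\sum_{j<w}\|b^j\theta\|^2$ changes by at most $1$ when $\theta$ changes by at most $b^{-w}$. So the sum in the first statement is
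$$\ll M\sum_{r=0}^{b^w-1}\prod_{t=1}^w\exp(-c_0k\|r/b^t\|^2).$$
We sum over the digits of $r$, starting with the leading one. For any $\theta$, at most one $a\in\{0,\ldots,b-1\}$ satisfies $\|\theta+a/b\|<1/(2b)$. Each digit therefore contributes a factor of at most $1+b\exp(-c_0k/(4b^2))$, and this is at most $b^\epsilon$ when $k$ is large.

For the second statement, note that $hq+m$ takes each value modulo $b^i$ at most $|h|b^{n-i}$ times. Apply the first statement with $M=O(|h|b^{n-w})$ and use Markov's inequality.
\end{proof}

We now come to the main estimate. Counting the digit patterns of $hq$, as in the Erd\H{o}s--Kahane argument (see \cite{PSS}), would give an exceptional set of size $H^{O(\log(n/\log H))}$. That is not enough for an exact formula in any fixed dimension. We need the exponent of $H$ to be bounded.

\begin{prop}\label{prop:multipliers}
For every $\epsilon>0$ there exists $C=C(b,\epsilon)\geq3$ such that, for all $n,H\in\N$, all but at most $C(nH)^C$ of the integers $1\leq q\leq b^n$ satisfy
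\begin{equation}\label{eq:multipliers}
\sum_{|h|\leq H}\Phi_n(hq/b^n)\leq CH^{\epsilon}.
\end{equation}
\end{prop}
\begin{proof}
In this proof the implied constants depend only on $b$ and $\epsilon$. Let $w$ be the least integer with $b^w\geq16bH^2$, and let $k=k(\epsilon/2)$. Given $q$, put $\theta_i=q/b^i\in\R/\Z$. Then $\theta_0=0$ and $\theta_{i-1}=b\theta_i$, and $\theta_n$ determines $q$. Call a position $i\in[w,n]$ \emph{regular} if $\|h\theta_i\|\geq b^{-w}$ for all $1\leq h\leq2H$, and \emph{irregular} otherwise.

Suppose that there are regular positions $i_1,\ldots,i_k$ at mutual distance at least $w$. For each $r$, the points $h\theta_{i_r}$ with $|h|\leq H$ are $b^{-w}$-separated. By H\"older's inequality and Lemma \ref{lem:sieve},
$$\sum_{|h|\leq H}\Phi_n(hq/b^n)\leq\sum_{|h|\leq H}\prod_{r=1}^k\Phi_w(h\theta_{i_r})\leq\prod_{r=1}^k\Big(\sum_{|h|\leq H}\Phi_w(h\theta_{i_r})^k\Big)^{1/k}\ll b^{\epsilon w/2}\ll H^\epsilon.$$
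So \eqref{eq:multipliers} holds for such $q$.

It remains to count the other $q$. For each of them, the regular positions and the positions below $w$ lie in a set $V\subset[1,n]$ which is a union of at most $k$ intervals, each containing at most $2w$ integers. We may take these intervals to be $[1,w)$ and intervals of radius $w-1$ about a maximal $w$-separated set of regular positions, truncated to $[1,n]$. There are then $O(n^k)$ possibilities for $V$. Its complement in $[1,n]$ consists of at most $k$ runs of irregular positions.

If $i$ is irregular, then $\theta_i$ is within $b^{-w}$ of a rational $r_i\in\R/\Z$ with denominator at most $2H$. Distinct rationals of this kind are at least $1/(4H^2)$ apart. If $i-1$ is also irregular, then
$$\|r_{i-1}-br_i\|\leq(b+1)b^{-w}<\frac{1}{4H^2},$$
and so $r_{i-1}=br_i$. Thus all the $r_i$ in a run are determined by the last one, for which there are $O(H^2)$ choices.

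Finally, $\theta_i$ is one of the $b$ solutions of $b\theta=\theta_{i-1}$, and these solutions are $1/b$ apart. If $i\notin V$, then $r_i$ determines which solution it is. If $i\in V$, there are $b$ choices. The number of $q$ is therefore $\ll n^kH^{2k}b^{2kw}\ll n^kH^{6k}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:dimension}, \ref{thm:count} and \ref{thm:alld}}
We begin with Theorem \ref{thm:count}, since it supplies the upper bound in Theorem \ref{thm:dimension}.

\subsection{Proof of Theorem \ref{thm:count}}
Let $n\geq1$ and $J\geq0$ be integers, and write
$$T=b^n,\qquad\eta=b^{-J},\qquad\delta=\eta/T.$$
For $T/b<q\leq T$, let $A_l(q)$ be the number of integers $p$ with $\dist(p/q,K_l)\leq b\delta$. By summing over $b$-adic ranges of $q$, it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_{T/b<q\leq T}\ \prod_{l=1}^dA_l(q)\ll\delta^{-\Delta}\big(T\eta^d+n^C\eta^{\Delta}\big)=T^{d+1}\delta^{d-\Delta}+n^CT^\Delta.
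\end{equation}
The left hand side decreases as $J$ increases, and $T\eta^d\leq\eta^\Delta$ when $J\geq n/(d-\Delta)$. So we may assume that
\begin{equation}\label{eq:Jsmall}
J\leq\frac{n}{d-\Delta}+1.
\end{equation}

Let $f_l(q)=\mu_l(\{x:\|qx\|\leq2b\eta\})$. For each $p$ counted by $A_l(q)$, choose a point of $K_l$ within $b\delta$ of $p/q$. The balls of radius $\delta$ about these points have bounded overlap, and $\|qx\|\leq2b\eta$ on each of them. Hence $A_l(q)\ll\delta^{-\kappa_l}f_l(q)$. Writing $f(q)=\prod_lf_l(q)$, we have to show that
\begin{equation}\label{eq:goal2}
\sum_{T/b<q\leq T}f(q)\ll T\eta^d+n^C\eta^\Delta.
\end{equation}

The next lemma turns equidistribution at a coarse scale $1/H$ into a saving at the fine scale $\eta$.

\begin{lemma}\label{lem:saving}
Let $T/b<q\leq T$ and $1\leq H\leq1/\eta$. If $\sum_{|h|\leq H}\Phi_n(hq/b^n)\leq M$, then
$$f(q)\ll\eta^\Delta H^{-(d-\Delta)}M^d.$$
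\end{lemma}
\begin{proof}
Let $x$ have law $\mu_l$. Write $x=X+b^{-n}y$, where $X$ is the sum of the first $n$ terms of its expansion. Then $y$ has law $\mu_l$ and is independent of $X$. Moreover $qx=qX+\lambda y$, where $\lambda=q/T\in(1/b,1]$.

If $\|qx\|\leq2b\eta$, then $qX$ lies within $2b\eta$ of $-\lambda K_l$ modulo $1$. This neighbourhood is covered by $O(H^{\kappa_l})$ arcs of length $1/H$. By \eqref{eq:majorant} and (F1), the probability that $qX$ lies in it is $\ll H^{\kappa_l-1}M$. Given $X$, the probability that $\|qx\|\leq2b\eta$ is $\ll\eta^{\kappa_l}$ by \eqref{eq:frostman}. Thus $f_l(q)\ll\eta^{\kappa_l}H^{\kappa_l-1}M$, and we multiply over $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Apply Proposition \ref{prop:multipliers} with $\epsilon=(1-\kappa_+)/2$, and let $C$ be the resulting constant. By \eqref{eq:large} we have $\epsilon d\leq(d-\Delta)/2$. Let $v(q)$ be the largest $v\in\{0,\ldots,J\}$ for which \eqref{eq:multipliers} holds with $H=b^v$. It is well defined, since \eqref{eq:multipliers} always holds when $H=1$. Lemma \ref{lem:saving} gives
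\begin{equation}\label{eq:fv}
f(q)\ll\eta^\Delta b^{-v(q)(d-\Delta)/2}.
\end{equation}
We divide the denominators into three classes.

First consider those $q$ with $v(q)=v<J$. They fail \eqref{eq:multipliers} for $H=b^{v+1}$, so there are $\ll n^Cb^{Cv}$ of them. When $d$ is large we have $(d-\Delta)/2\geq C+1$. By \eqref{eq:fv}, their total contribution over all $v$ is $\ll n^C\eta^\Delta$.

Next consider those $q$ with $\Phi_n(hq/b^n)\leq\eta$ for all $0<|h|\leq1/\eta$. Lemma \ref{lem:saving} applies with $H=1/\eta$ and $M=3$, and gives $f(q)\ll\eta^d$. These denominators contribute $\ll T\eta^d$.

Every remaining $q$ has $v(q)=J$ and satisfies $\Phi_n(hq/b^n)>\eta$ for some $0<|h|\leq1/\eta$. By Lemma \ref{lem:sieve}, the number of such $q$ is $\ll\eta^{-2-k(1/4)}T^{1/4}$. When $d$ is large this is $\ll T^{1/2}$, by \eqref{eq:large} and \eqref{eq:Jsmall}. By \eqref{eq:fv} they contribute
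$$\ll T^{1/2}\eta^{(d+\Delta)/2}=(T\eta^d\cdot\eta^\Delta)^{1/2}\leq T\eta^d+\eta^\Delta.$$
This proves \eqref{eq:goal2}, and with it the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dimension}}
Let $\Psi$ be decreasing with lower order $\tau$. We first prove the upper bound. Let $1<\tau'<\tau$ and $\delta_n=b^{-(n-1)\tau'}$. For every large $n_0$, the set $K\cap W(\Psi)$ is covered by the balls $B(\p/q,\delta_n)$ that meet $K$, where $n\geq n_0$ and $b^{n-1}<q\leq b^n$. By Theorem \ref{thm:count},
$$\sum_n\cN_K(b^n,\delta_n)\,\delta_n^{\,u}<\infty\qquad\textrm{whenever}\qquad u>\max\left\{\Delta+\frac{d+1}{\tau'}-d,\ \frac{\Delta}{\tau'}\right\}.$$
Letting $\tau'\to\tau$ gives
\begin{equation}\label{eq:upper}
\dim_H(K\cap W(\Psi))\leq s(\tau).
\end{equation}

For the lower bound, let $N=N(n)$ be the least integer with $b^{2-N}\leq\Psi(b^n)$. Since $\Psi$ is decreasing, $N/n\to\tau$ along some sequence of $n$. In the rest of this subsection $n$ is a large member of this sequence.

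We treat the two expressions in $s(\tau)$ separately. The lower bound $\Delta/\tau$ holds in every dimension, and is essentially that of \cite{LSV}.

\begin{lemma}\label{lem:second}
Let $d\geq1$ and $\tau\geq1$, and suppose that $N\geq n$. There is a non-zero measure on $K\cap W(\Psi)$ which gives zero mass to every set of dimension less than $\Delta/\tau$. The approximating rationals may be taken to lie in $K$.
\end{lemma}
\begin{proof}
Fix $\mathbf{a}\in D_1\times\cdots\times D_d$. Let $F_n$ be the indicator of the event that the digits in positions $n,\ldots,N$ all equal $\mathbf{a}$, divided by the probability of this event. If $F_n(x)>0$, then $\pi(x)$ is within $b^{-N}$ of a point of $K$ with denominator $(b-1)b^{n-1}\leq b^n$.

The first assumption of Lemma \ref{lem:limsup} is clear. The sum $\cE_j(F_n\mu)$ equals $b^{-\Delta\min(j,n-1)}$ for $j\leq N$, and equals $b^{-\Delta(n-1+j-N)}$ for $j>N$. In both cases it is $\ll b^{-j\Delta n/N}$. So Lemma \ref{lem:limsup} applies with $s=\Delta/\tau$.
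\end{proof}

From now on we assume that $1+1/d\leq\tau\leq\tau_c$, and we put
$$s=\Delta+\frac{d+1}{\tau}-d,\qquad\beta=\Delta-s.$$
Then $0\leq\beta\leq d(\tau-1)\leq1/(1-\kappa_+)$. In particular $\beta$ is bounded in terms of $b$, and $s\geq d\kappa_-/2$ when $d$ is large. Write
$$T=b^n,\qquad J=N-n,\qquad\eta=b^{-J}.$$
We have
\begin{equation}\label{eq:Jrange}
(1-o(1))\frac nd\leq J\leq(1+o(1))\frac{n}{d-\Delta}.
\end{equation}
Consequently, if $B$ and $\gamma>0$ depend only on $b$, then $\eta^{-B}\leq T^\gamma$ when $d$ is large.

We will approximate by rationals whose denominators are suitable primes. Put
$$A=8k(1/2)+14,\qquad k=k\Big(\frac{1}{16A}\Big),\qquad w=2AJ,\qquad i_r=n-rw\quad(0\leq r<k).$$
When $d$ is large we have $kw\leq n/2$. Call a prime $q\in(T/2,T]$ \emph{good} if
$$\Phi_{AJ}(hq/b^{i_r})\leq\eta^4\qquad\textrm{for all }0\leq r<k\textrm{ and }0<|h|\leq\eta^{-3}.$$
By Lemma \ref{lem:sieve}, the number of integers $q\leq T$ failing this condition is
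$$\ll\eta^{-6-4k(1/2)}\,T\,b^{-AJ/2}=T\eta.$$
By Chebyshev's estimate and \eqref{eq:Jrange}, the set $Q$ of good primes therefore satisfies $\#Q\gg T/n$.

For a digit sequence $x=(a_t)$ in one coordinate, write $\bar x=\sum_{t\leq N}a_tb^{-t}$. Every good prime $q$ has the following two properties, for each $r$ and in each coordinate.
\begin{enumerate}
\item[(G1)] Conditionally on all digits outside the positions $(i_r-AJ,i_r]$, the event $\|q\bar x\|\leq\eta$ has probability $2\eta(1+O(\eta^2))$.
\item[(G2)] We have $\|hq/b^{i_r}\|\geq b^{-AJ}$ for all $0<|h|\leq\eta^{-3}$.
\end{enumerate}
Property (G1) follows from \eqref{eq:majorant} and (F2). Property (G2) holds because $\Phi_{AJ}(\theta)\gg1$ when $\|\theta\|<b^{-AJ}$.

The next lemma shows that no two good primes are strongly correlated. Let
$$c=\min\{1/8,\ \kappa_-/4\}.$$

\begin{lemma}\label{lem:pair}
If $q,q'\in Q$ are distinct, then in each coordinate
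$$\P\big(\|q\bar x\|\leq\eta,\ \|q'\bar x\|\leq2\eta^{1/2}\big)\ll\eta^{1+c}.$$
\end{lemma}
\begin{proof}
Let $R$ be the set of $(h,h')\in\Z^2$ with $|h|\leq\eta^{-1}$ and $|h'|\leq\eta^{-1/2}$. For each $r$ put
$$L_r=\{(h,h')\in R-R:\ \|(hq+h'q')/b^{i_r}\|\leq b^{-w}\}.$$
An arc of length $b^{-w}$ contains $(hq+h'q')/b^{i_r}$ for at most $\#L_r$ elements of $R$.

Suppose first that $\#L_r\leq\eta^{-1/4}$ for every $r$. The $k$ blocks $(i_r-w,i_r]$ are disjoint. So \eqref{eq:majorant}, H\"older's inequality and Lemma \ref{lem:sieve} give
$$\sum_{(h,h')\in R}|\E\,e((hq+h'q')\bar x)|\ll\eta^{-1/4}b^{w/(16A)}=\eta^{-3/8}.$$
By (F1), the probability in question is $\ll\eta\cdot\eta^{1/2}\cdot\eta^{-3/8}=\eta^{9/8}$.

Now suppose that $\#L_r>\eta^{-1/4}$ for some $r$. If $(h_1,h_1')$ and $(h_2,h_2')$ belong to $L_r$, then $u=h_1h_2'-h_2h_1'$ satisfies
$$|u|\leq8\eta^{-3/2}\qquad\textrm{and}\qquad\|uq/b^{i_r}\|\leq4\eta^{-1/2}b^{-w}<b^{-AJ}.$$
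So $u=0$ by (G2), and $L_r$ is contained in a line. By the pigeonhole principle, two elements of $L_r$ differ by a non-zero vector $(h,h')$ with $|h|\ll\eta^{-3/4}$ and $|h'|\ll\eta^{-1/4}$. Put $m=hq+h'q'$. Then $\|m/b^{i_r}\|\leq2b^{-w}$. Also $m\neq0$, because $q$ and $q'$ are distinct primes larger than $|h|$ and $|h'|$.

On the event in the statement we have $\|m\bar x\|\ll\eta^{1/4}$. Write $\bar x=x'+x''$, where $x''$ is the contribution of the positions $(i_r-AJ,i_r]$. The number $b^{i_r}x''$ is an integer less than $b^{AJ}$, so $\|mx''\|\leq2b^{AJ-w}=2\eta^A$. Our event is therefore contained in
$$\{\|mx'\|\leq B\eta^{1/4}\}\cap\{\|q\bar x\|\leq\eta\}$$
for some constant $B$. Given $x'$, the second event has probability $\ll\eta$ by (G1). The first event implies that $\|m\bar x\|\ll\eta^{1/4}$. Since $|m|b^{-N}\ll\eta^{1/4}$, the same bound holds for the untruncated expansion. By \eqref{eq:frostman2}, the first event has probability $\ll\eta^{\kappa_-/4}$. This completes the proof.
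\end{proof}

For $x=(x_1,\ldots,x_d)\in\Sigma$ define
$$F_n(x)=\frac{1}{\#Q\,(2\eta)^d}\,\#\{q\in Q:\ \|q\bar x_l\|\leq\eta\textrm{ for all }1\leq l\leq d\}.$$
This function depends only on the first $N$ digits. If $F_n(x)>0$, then for some $q\in Q$ and $\p\in\Z^d$,
\begin{equation}\label{eq:inW}
|\pi(x)-\p/q|\leq\eta/q+b^{-N}\leq3b^{-N}\leq\Psi(b^n)\leq\Psi(q).
\end{equation}

\begin{prop}\label{prop:energy}
When $d$ is large, the functions $F_n$ satisfy the assumptions of Lemma \ref{lem:limsup} with $s=\Delta+(d+1)/\tau-d$.
\end{prop}
\begin{proof}
Write $\cE_j=\cE_j(F_n\mu)$. Let $U$ be a cylinder of level $j\leq n-w$. Property (G1) with $r=0$ gives
$$\int_UF_n\,d\mu=(1+O(\eta^2))\mu(U).$$
This proves the first assumption, and it shows that $\cE_j\ll b^{-j\Delta}$ for $j\leq n-w$. For $j>N$ we have $\cE_j=b^{-(j-N)\Delta}\cE_N$. Since $n-w\geq n/2$, it remains only to prove that
\begin{equation}\label{eq:energygoal}
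\cE_j\ll b^{-js+o(n)}\qquad\textrm{uniformly for }n-w<j\leq N.
\end{equation}

Fix such a $j$. In the $l$th coordinate, let $x$ and $y$ be random digit sequences which agree in their first $j$ digits and are independent afterwards. Put
$$P_l(q,q')=\P(\|q\bar x\|\leq\eta,\ \|q'\bar y\|\leq\eta).$$
Then
\begin{equation}\label{eq:energy}
\cE_j=\frac{b^{-j\Delta}}{(\#Q)^2(2\eta)^{2d}}\sum_{q,q'\in Q}\ \prod_{l=1}^dP_l(q,q').
\end{equation}

Call the pair $(q,q')$ \emph{typical} if
$$\Phi_{n-w}\big((hq+h'q')/b^{n-w}\big)\leq\eta^4\qquad\textrm{for all }(h,h')\neq(0,0)\textrm{ with }|h|,|h'|\leq\eta^{-3}.$$
The first $n-w$ digits of $x$ and $y$ coincide. So for a typical pair, \eqref{eq:majorant} and (F2) give $P_l(q,q')\ll\eta^2$. The typical pairs thus contribute $\ll b^{-j\Delta}\leq b^{-js}$ to \eqref{eq:energy}.

Let $\gamma=c/4$ and fix $q\in Q$. The condition above holds when $h'=0$, because $q$ is good and $i_1=n-w$. Apply Lemma \ref{lem:sieve} to each $(h,h')$ with $h'\neq0$. It shows that the number of $q'$ for which $(q,q')$ is not typical is
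\begin{equation}\label{eq:atypical}
\ll\eta^{-9-4k(\gamma/2)}\,b^w\,T^{\gamma/2}\leq T^\gamma,
\end{equation}
provided $d$ is large.

We next give a bound that is valid for every pair. Let $j'=\max(j,n)$, and condition on $x$ and on the first $j'$ digits of $y$. The inequality $\|q'\bar y\|\leq\eta$ then confines $y$ to $O(1)$ intervals of length $O(b^{-N})$. So it has conditional probability $\ll b^{-\kappa_l(N-j')}$. Together with (G1), this gives
\begin{equation}\label{eq:trivial}
\prod_{l=1}^dP_l(q,q')\ll\eta^db^{-\Delta(N-j')}.
\end{equation}
We also note that
\begin{equation}\label{eq:Lambda}
\frac{b^{-N\Delta}}{\#Q\,\eta^d}\ll n\,b^{-N\Delta+dN-(d+1)n}=b^{-Ns+o(n)}.
\end{equation}

Suppose that $j\leq N-J/2$. By \eqref{eq:atypical}, \eqref{eq:trivial} and \eqref{eq:Lambda}, the pairs that are not typical contribute
$$\ll T^\gamma b^{-Ns+\Delta(j'-j)+o(n)}=b^{-js+o(n)}\cdot T^\gamma b^{-(N-j')s+\beta(j'-j)}.$$
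Here $N-j'\geq J/2$ and $j'-j\leq w=2AJ$. When $d$ is large we have $2A\beta\leq s/4$, so the final factor is at most $T^\gamma b^{-Js/4}$. By \eqref{eq:Jrange} and the bound $s\geq d\kappa_-/2$, we have $Js/4\geq(1-o(1))n\kappa_-/8$. Since $\gamma\leq\kappa_-/16$, the final factor is at most $1$.

Suppose instead that $N-J/2<j\leq N$. By \eqref{eq:trivial} and \eqref{eq:Lambda}, the pairs with $q=q'$ contribute $\ll b^{-Ns+o(n)}\leq b^{-js+o(n)}$. For $q\neq q'$ we use the bound $|q'\bar x-q'\bar y|\leq b^{n-j}\leq\eta^{1/2}$. It allows us to apply Lemma \ref{lem:pair}, which gives $P_l(q,q')\ll\eta^{1+c}$. By \eqref{eq:atypical} and \eqref{eq:Lambda}, the pairs with $q\neq q'$ that are not typical contribute
$$\ll T^\gamma\eta^{cd}\,b^{-Ns+(N-j)\Delta+o(n)}=b^{-js+o(n)}\cdot T^\gamma\eta^{cd}b^{\beta(N-j)}.$$
When $d$ is large we have $\beta\leq cd$, and hence $b^{\beta(N-j)}\leq\eta^{-cd/2}$. By \eqref{eq:Jrange}, the final factor is at most $T^{\gamma-c/2+o(1)}\leq1$. This proves \eqref{eq:energygoal}.
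\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
If $\tau\geq\tau_c$, apply Lemma \ref{lem:second}. If $\tau\leq\tau_c$, apply Lemma \ref{lem:limsup}, using Proposition \ref{prop:energy} and \eqref{eq:inW}. In either case we obtain a non-zero measure on $K\cap W(\Psi)$ which gives zero mass to every set of dimension less than $s(\tau)$. Together with \eqref{eq:upper}, this proves the first statement.

Now take $\Psi(q)=q^{-\tau}$. The function $s(\cdot)$ is strictly decreasing. By \eqref{eq:upper}, our measure therefore gives zero mass to $K\cap W(\tau')$ for every $\tau'>\tau$. So it is carried by the points with approximation exponent $\tau$. The set of these points is contained in $W(\Psi')$ for every $\Psi'(q)=q^{-\tau'}$ with $\tau'<\tau$. The covering argument leading to \eqref{eq:upper} then shows that its dimension is at most $s(\tau)$. This proves the second statement.
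\end{proof}

\subsection{Proof of Theorem \ref{thm:alld}}
The lower bound is Lemma \ref{lem:second}. For the upper bound, let $T=b^n$ and $\delta=(T/b)^{-\tau}$. For $q\leq T$, let $A_l(q)$ now denote the number of integers $p$ with $\dist(p/q,K_l)\leq\delta$. When $n$ is large we have $\delta\leq1/T$, and so $A_l(q)\ll T^{\kappa_l}$. We will show that for each $l$,
\begin{equation}\label{eq:first}
\sum_{q\leq T}A_l(q)\ll T^{1+C/\log\tau}.
\end{equation}
Using \eqref{eq:first} in a coordinate of largest dimension gives
$$\cN_K(T,\delta)\ll T^{\Delta+1-\max_l\kappa_l+C/\log\tau}.$$
The theorem then follows from the natural covering.

The set $K_l$ is a closed proper subset of $\R/\Z$, and it is invariant under multiplication by $b$. Choose $\epsilon_0>0$ and a real trigonometric polynomial $g$ of mean zero such that $g\geq1$ on the $\epsilon_0$-neighbourhood of $K_l$. Let $B=\sum_h|\hat g(h)|$, and choose $r$ with $\deg g<b^r$. These choices depend only on the digit set. Put
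$$L=\Big\lfloor\frac{\tau n}{2r}\Big\rfloor,\qquad k=\Big\lceil\frac{2\log T}{\log\tau}\Big\rceil,\qquad F(x)=\Big(\frac1L\sum_{t=0}^{L-1}g(b^{rt}x)\Big)^{2k}.$$
Then $F\geq0$. Suppose that $\dist(x,K_l)\leq\delta$ and that $n$ is large. Then each $b^{rt}x$ with $t<L$ lies within $\epsilon_0$ of $K_l$ modulo $1$, and so $F(x)\geq1$. Consequently
\begin{equation}\label{eq:divisors}
\sum_{q\leq T}A_l(q)\ll\sum_{q\leq T}\ \sum_{p=1}^{q}F(p/q)=\sum_{m\in\Z}\hat F(m)\sum_{q\leq T,\ q\mid m}q.
\end{equation}

The polynomial $g$ has no frequency divisible by $b^r$. With respect to Lebesgue measure, the functions $g(b^{rt}x)$ are therefore reverse martingale differences bounded by $B$. The Azuma--Hoeffding inequality gives
$$\hat F(0)\leq2(2kB^2/L)^k.$$
When $\tau$ is large in terms of $b$, and $n$ is large, we have $2kB^2/L\leq\tau^{-1/2}$. Hence $\hat F(0)\leq2/T$, and the term $m=0$ contributes $O(T)$ to \eqref{eq:divisors}.

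Every other frequency of $F$ satisfies $0<|m|\leq2kb^{rL}\leq T^\tau$, and so has $T^{o(1)}$ divisors. Moreover
$$\sum_m|\hat F(m)|\leq B^{2k}\ll T^{4\log B/\log\tau}.$$
These frequencies thus contribute at most $T^{1+4\log B/\log\tau+o(1)}$. This proves \eqref{eq:first}.\qed

\section{An example}\label{sec:example}
We end by showing that Theorem \ref{thm:dimension} needs a lower bound on $d$, and that this bound must grow with $b$. In low dimensions, a single edge of $K$ can contain more well approximable points than the formula allows.

\begin{example}
Let $b\geq5$ and $2\leq d<1+\log_2(b-1)$. Take $D_l=\{0,1\}$ for $l<d$, and take $D_d=\{0,\ldots,b-2\}$. Then
$$\Delta=(d-1)\kappa_-+\kappa_+.$$
By Dirichlet's theorem in one dimension, the edge $\{0\}^{d-1}\times K_d$ is contained in $W(2)$. Hence $\dim_H(K\cap W(2))\geq\kappa_+$.

On the other hand, our assumption on $d$ gives $(d-1)\kappa_-<\kappa_+$, and so $\Delta/2<\kappa_+$. Since $\kappa_-<1/2$, we also have
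$$\Delta+\frac{d+1}{2}-d=\kappa_++(d-1)\Big(\kappa_--\frac12\Big)<\kappa_+.$$
Thus $\dim_H(K\cap W(2))>s(2)$. It follows that $d_0\geq1+\log_2(b-1)$ whenever $b\geq5$.
\end{example}

\begin{thebibliography}{99}
\bibitem{Bak} S. Baker, \emph{Disintegration results for fractal measures and applications to Diophantine approximation}, arXiv:2501.09599.
\bibitem{BHZ1} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, J. Amer. Math. Soc. 39 (2026), 587--623.
\bibitem{BHZ2} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.
\bibitem{BFR} R. Broderick, L. Fishman and A. Reich, \emph{Intrinsic approximation on Cantor-like sets, a problem of Mahler}, Mosc. J. Comb. Number Theory 1 (2011).
\bibitem{BD} Y. Bugeaud and A. Durand, \emph{Metric Diophantine approximation on the middle-third Cantor set}, J. Eur. Math. Soc. 18 (2016), 1233--1272.
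\bibitem{Chen} S. Chen, \emph{The Hausdorff dimension of the intersection of $\psi$-well approximable numbers and self-similar sets}, preprint.
\bibitem{CVY} S. Chow, P. Varj\'u and H. Yu, \emph{Counting rationals and diophantine approximation in missing-digit Cantor sets}, arXiv:2402.18395.
\bibitem{Dav} E. Daviaud, \emph{Intrinsic Diophantine approximation by rationals of height with a bounded number of distinct prime factors}, arXiv:2602.02379.
\bibitem{DT} M. Drmota and R. Tichy, \emph{Sequences, discrepancies and applications}, Lecture Notes in Math. 1651, Springer, 1997.
\bibitem{HL1} Y. He and L. Liao, \emph{Jarn\'ik-type theorem for self-similar sets}, arXiv:2602.01307.
\bibitem{HL2} Y. He and L. Liao, \emph{Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\R^d$}, arXiv:2608.15686.
\bibitem{KL} O. Khalil and M. Luethi, \emph{Random walks, spectral gaps, and Khintchine's theorem on fractals}, Invent. Math. 232 (2023), 713--831.
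\bibitem{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004), 479--523.
\bibitem{LSV} J. Levesley, C. Salp and S. Velani, \emph{On a problem of K. Mahler: Diophantine approximation and Cantor sets}, Math. Ann. 338 (2007), 97--118.
\bibitem{Mah} K. Mahler, \emph{Some suggestions for further research}, Bull. Austral. Math. Soc. 29 (1984), 101--108.
\bibitem{May} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. 217 (2019), 127--218.
\bibitem{PSS} Y. Peres, W. Schlag and B. Solomyak, \emph{Sixty years of Bernoulli convolutions}, in Fractal geometry and stochastics II, Birkh\"auser, 2000, 39--65.
\bibitem{PR} T. Persson and H. Reeve, \emph{A Frostman-type lemma for sets with large intersections, and an application to Diophantine approximation}, Proc. Edinb. Math. Soc. 58 (2015), 521--542.
\bibitem{PV} A. Pollington and S. Velani, \emph{Metric Diophantine approximation and `absolutely friendly' measures}, Selecta Math. 11 (2005), 297--307.
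\bibitem{RSTW} A. Rahm, N. Solomon, T. Trauthwein and B. Weiss, \emph{The distribution of rational numbers on Cantor's middle thirds set}, Unif. Distrib. Theory 15 (2020), 73--92.
\bibitem{Wei} B. Weiss, \emph{Almost no points on a Cantor set are very well approximable}, Proc. R. Soc. Lond. A 457 (2001), 949--952.
\bibitem{Yu} H. Yu, \emph{Rational points near self-similar sets}, arXiv:2101.05910.
\end{thebibliography}

\end{document}
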